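\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\ep}{\hfill$\blacksquare$\medskip}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Absolutely Continuous Spectrum in Two Dimensions\\ from Independent Impurities}
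\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider magnetic Schr\"odinger operators and Dirac operators in the plane
whose coefficients are sums of independent, compactly supported impurities
placed at Poisson points. For an explicit isotropic impurity law we prove that
absolutely continuous spectrum fills a half line, respectively the whole line,
in the presence of an additional bounded potential of any size. The associated
quantum Hall network has purely absolutely continuous spectrum.
\end{abstract}

\section{Introduction, the operators and the results}

Scaling theory predicts that a spinless particle in a disordered plane has no
band of extended states \cite{aalr}. A magnetic field should change this only at
isolated energies, where the Hall conductance jumps \cite{h,t,cc}. Similar
predictions are made for random magnetic fields \cite{amw} and for Dirac
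particles in generic random potentials \cite{lfsg}. In spectral terms, a planar
operator built from independent impurities is not expected to have absolutely
continuous spectrum.

For the Anderson model with uniform single site law, recent preprints prove pure
point spectrum in dimension two \cite{oa2} and absolutely continuous spectrum at
weak disorder in higher dimensions \cite{oa1}. Much less is known in the plane
when time reversal symmetry is broken. For ergodic models there is dynamical
delocalization \cite{gks,prr}, which leaves the spectral type undecided.
Absolutely continuous spectrum that is stable under disorder is known along
edges and interfaces \cite{dp,fgw,bw,by}, including curved interfaces between
two sets that contain parabolic regions \cite{dsz}. These operators are not
ergodic in the plane.

Can independent impurities, spread homogeneously over the plane, produce
absolutely continuous spectrum? We show that they can, and that no amount of
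additional bounded disorder removes it. To our knowledge these are the first
such examples.

Each of our impurities is a disc filled with thin parallel stripes of
alternating sign. For $s\ge s_0\ge2$ define their half width, amplitude and
spacing, and the radius of the disc, by
\[
w(s)=s^{11},\qquad a(s)=e^{s^4},\qquad L(s)=e^{s^5},\qquad R(s)=L(s+\sqrt s).
\]
Fix smooth functions $b,\zeta:\bR\to[0,1]$ such that $b=1$ on $[-1,1]$, $b=0$
outside $(-2,2)$, $\zeta=1$ on $(-\infty,-1]$ and $\zeta=0$ on $[0,\infty)$.
With $e_\theta=(\cos\theta,\sin\theta)$ put
\[
f_{s,\theta,\tau}(x)=a(s)\,\zeta\big(|x|-R(s)\big)\sum_{n\in\bZ}(-1)^n\,
b\!\left(\frac{x\cdot e_\theta-(n+\tau)L(s)}{w(s)}\right).
\]
Let the points $(y,s,\theta,\tau)$ form a Poisson process on
$\bR^2\times[s_0,\infty)\times[0,2\pi)\times[0,2)$ with intensity
$(2\pi R(s))^{-2}\,dy\,ds\,d\theta\,d\tau$. Thus the positions $y$ form a
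homogeneous Poisson process of finite intensity, and the shapes
$f_{s,\theta,\tau}\in C_c^\infty(\bR^2)$ are independent and identically
distributed. The impurity field is
\begin{equation}\label{def:m}
m(x)=\sum_{(y,s,\theta,\tau)}f_{s,\theta,\tau}(x-y).
\end{equation}
It is smooth, mixing and isotropic, has mean zero and has all moments, see
Proposition~\ref{p:field}.

Write $\sigma_1,\sigma_2,\sigma_3$ for the Pauli matrices,
$\sigma=(\sigma_1,\sigma_2)$, and $\Pi=-i\nabla-A$ for a real vector potential
$A$. We say that the absolutely continuous spectrum of an operator \emph{fills}
a set $\Sigma$ if the absolutely continuous part has a nonzero spectral
projection on every Borel subset of $\Sigma$ of positive Lebesgue measure.

\begin{theorem}\label{thm:main}
For almost every $m$ the following holds, simultaneously for all $A$ and $V$.
\begin{enumerate}
\item Let $A$ be smooth and polynomially bounded, and let $B=\curl A$ differ
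from $m$ by a bounded function. For every bounded real $V$ the absolutely
continuous spectrum of
\[
H=(-i\nabla-A)^2-B+V\qquad\text{on }L^2(\bR^2)
\]
fills $(\|V\|_\infty,\infty)$.
\item For the same $A$ and every bounded Hermitian matrix potential $V$, the
absolutely continuous spectrum of $\sigma\cdot\Pi+V$ on $L^2(\bR^2,\bC^2)$ fills
$\{E:|E|>\|V\|_\infty\}$.
\item Let $A$ be measurable and polynomially bounded, and let $V$ be Hermitian
with $|V(x)|\le C\log^N(e+|x|)$ for some $C,N$. The absolutely continuous
spectrum of $\sigma\cdot\Pi+m\sigma_3+V$ fills $\bR$.
\end{enumerate}
\end{theorem}

For $B=m$ one can take $A(x)=(-x_2,x_1)\int_0^1m(tx)\,t\,dt$. Then $H-V$ is one
spin component of the Pauli operator in a Poisson magnetic field of mean zero.
The potential $V$ may be a realization of a bounded alloy potential of any
strength.

In the network model of \cite{cc} we can determine the spectral type completely.
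Colour the faces of $\bZ^2$ as a chessboard, and orient each link so that its
black face is on the left. A link $e$ ending at the vertex $v$ has a left
successor $e'$ and a right successor $e''$. For an energy $E\in\bR$ and saddle
heights $m(v)$ put
\[
S\delta_e=t_v\delta_{e'}+ir_v\delta_{e''},\qquad
t_v=(1+e^{E-m(v)})^{-1/2},\qquad r_v=(1-t_v^2)^{1/2}.
\]
Let $U=SD_\omega$, where $D_\omega\delta_e=\omega_e\delta_e$ and $|\omega_e|=1$.

\begin{theorem}\label{thm:network}
For almost every $m$ and every $E$, the absolutely continuous spectrum of $U$
fills the unit circle for all $\omega$. If the phases are independent and
uniformly distributed, the spectrum is almost surely purely absolutely
continuous.
\end{theorem}

\begin{remark}\rm
The field $m$ is unbounded, and the mean area of the discs is infinite. We prove
nothing about impurities of bounded size, for which the prediction above remains
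open. In Theorem~\ref{thm:main} we do not exclude additional singular spectrum.
\end{remark}

The proof rests on a percolation property: both signs of $m$ form corridors that
lead to infinity and widen on the way. By contrast, level lines are bounded for
large classes of positively associated fields and of symmetric shot noise fields
\cite{al,lm}. Coexistence of two infinite phases is known for specially
constructed dependent lattice models \cite{hm}. We obtain it from an independent
superposition in Section~\ref{s:corridors}, by letting each impurity carry its
own alternation of signs.

The two corridors join to form a cut of the plane. In Section~\ref{s:trace} we
show that the current across the cut is trace class at the relevant energies.
Its trace is computed in Sections~\ref{s:dilation} and~\ref{s:magnetic}.
Here we adapt known ideas to unbounded coefficients and logarithmically wide
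corridors. The expression of the current through a unitary is that of
\cite{krs,eg}. That a nonzero index forces absolutely continuous spectrum was
shown in \cite{abj2,bw}. Curved geometries are reduced to straight ones by a
local limit in \cite{dz}, and cuts that depend on the disorder occur in
\cite{bal}. Section~\ref{s:network} treats the network.

\section{Corridors in the Poisson field}\label{s:corridors}

We write $\cB(x,r)$ for an open disc, $\langle x\rangle=1+|x|$ and
$\rho(x)=\log^2(e+|x|)$.

\begin{propo}\label{p:field}
The field $m$ is stationary, mixing and isotropic, and $-m$ has the same law.
Almost surely $m$ is smooth and $|m(x)|\le C\langle x\rangle$. All moments of
$m(0)$ are finite. They tend to zero as $s_0\to\infty$, and so does
$\bP(m(0)\ne0)$. The covariance is $O(|x|^{-1+\varepsilon})$ for every
$\varepsilon>0$.
\end{propo}

\noindent{\bf Proof.} Since $\tau$ is uniform, the scales of the impurities
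whose support meets a given unit square form a Poisson process of intensity at
most $Cw(s)/L(s)$. For every $p\ge0$ the integral $\int a^pw/L\,ds$ converges.
So there are finitely many such impurities, and the sum of their amplitudes has
all moments. This gives smoothness and the statements on $m(0)$. The third
moment and the Borel--Cantelli lemma give the growth bound.

The invariance properties and mixing are inherited from the Poisson process; the
shift $\tau\mapsto\tau+1$ modulo $2$ changes the sign. By Campbell's formula the
covariance is bounded by $C\int_{2R(s)\ge|x|}a^2w/L\,ds$. This is
$|x|^{-1+o(1)}$, because $R=L^{1+o(1)}$ and $a^2w=L^{o(1)}$.\ep

A \emph{cut} is a simple, locally finite polygonal line $\gamma$ that tends to
infinity in both directions. It is divided, at an interior point of one of its
segments, into two halves $\gamma_+$ and $\gamma_-$. We require that, for some
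$c>0$,
\begin{equation}\label{eq:cut}
\dist(x,\gamma_\mp)\ge c\rho(x)\qquad
\text{for all }x\in\gamma_\pm\text{ outside a bounded set.}
\end{equation}

\begin{propo}\label{p:corridors}
Almost surely there are a cut $\gamma$ and $r_0>0$ such that
\[
\pm m(y)\ge\exp\big((\log|y|)^{3/4}\big)\qquad
\text{for }y\in\cB(x,\rho(x)),\quad x\in\gamma_\pm,\quad|x|\ge r_0 .
\]
\end{propo}

\noindent{\bf Proof.} Call an impurity \emph{covering} if $|y|<R(s)$. The scales
$s_1<s_2<\dots$ of the covering impurities form a Poisson process of rate one.
Given these scales, the variables $y_i/R(s_i)$, $\theta_i$, $\tau_i$ are
independent and uniform. The other impurities are independent of the covering
ones. We abbreviate $L_i=L(s_i)$ and so on.

The stripes of the $i$-th covering impurity are centred on parallel lines. The
origin lies between two consecutive lines, a positive one $K_i^+$ and a negative
one $K_i^-$. Let $d_i$ be its distance from $K_i^+\cup K_i^-$; then $d_i/L_i$ is
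uniform on $[0,1/2]$. By the law of large numbers and the Borel--Cantelli lemma,
almost surely for all large $i$,
\begin{gather*}
i/2\le s_i\le2i,\qquad i^{-2}\le s_{i+1}-s_i\le2\log i,\\
d_i\ge i^{-2}L_i,\qquad|\sin(\theta_{i+1}-\theta_i)|\ge i^{-2},\qquad
|y_i|\le(1-i^{-2})R_i .
\end{gather*}
Put $r_i=2i^2L_{i+1}$. For large $i$ the first line implies
\begin{equation}\label{eq:scales}
\frac{L_{i+1}}{L_i}\ge e^{i^2/4},\qquad\frac{a_{i+1}}{a_i}\ge e^{i/2},\qquad
R(s_i-1)\ge e^ir_i,\qquad\log r_i=(1+o(1))s_i^5 .
\end{equation}

We claim that on $\cB(0,2r_i)$ all impurities other than the covering ones with
indices $i$ and $i+1$ together contribute $o(a_i)$. Those with indices $j<i$
contribute at most $ia_{i-1}=o(a_i)$. Those with indices $j\ge i+2$ vanish
there, since $d_j-2w_j>2r_i$.

Now condition on the covering impurities. The mean number of other impurities
with $s\ge s_i-1$ whose disc meets $\cB(0,2r_i)$ is
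\[
\int_{s_i-1}^\infty\frac{(R(s)+2r_i)^2-R(s)^2}{R(s)^2}\,ds
\le\frac{8r_i}{R(s_i-1)}\le8e^{-i}.
\]
So for large $i$ there are none. The number of non-covering impurities with
$s<s_i-1$ whose disc meets a given unit disc is Poisson with mean at most $8i$.
It exceeds $i^6$ with probability at most $e^{-i^6}$, while $\cB(0,2r_i)$ is
covered by $e^{O(i^5)}$ unit discs. Hence for large $i$ these impurities
contribute at most $i^6a(s_i-1)=o(a_i)$. The claim follows.

Let $p_i^\pm$ be the intersection point of $K_i^\pm$ and $K_{i+1}^\pm$. Then
\[
|p_i^\pm|\le\frac{L_i+L_{i+1}}{|\sin(\theta_{i+1}-\theta_i)|}\le r_i .
\]
The segment $\Sigma_i^\pm=[p_{i-1}^\pm,p_i^\pm]$ lies on $K_i^\pm$, in the
region $d_i\le|x|\le r_i$.

Consider $\Sigma_i^+$. By \eqref{eq:scales},
$|p_{i-1}^+|\le r_{i-1}\le d_{i+1}/2$. So its first endpoint lies between
$K_{i+1}^+$ and $K_{i+1}^-$, at distance at least $d_{i+1}/2$ from the latter.
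Its second endpoint lies on $K_{i+1}^+$. By convexity the whole segment is at
distance at least $d_{i+1}/2>2w_{i+1}+w_i$ from all negative lines of impurity
$i+1$. That impurity is therefore nonnegative on the $w_i$-neighbourhood of
$\Sigma_i^+$. Impurity $i$ equals $a_i$ there, because $R_i-|y_i|\ge2r_i+1$.

The same reasoning applies to $\Sigma_i^-$. With the claim we obtain
\[
\pm m\ge a_i/2\qquad\text{on the $w_i$-neighbourhood of }\Sigma_i^\pm .
\]
For large $i$ we have $\rho\le4s_i^{10}\le w_i$ on $\Sigma_i^\pm$, and
$a_i/2\ge\exp((\log2r_i)^{3/4})$.

Concatenate the $\Sigma_i^\pm$ for large $i$ and erase loops. Since
$d_i\to\infty$, this gives two disjoint simple paths tending to infinity. Join
them by a segment that meets them only at its endpoints, and drop the initial
pieces up to these endpoints. Divide the resulting line at the midpoint of the
new segment. Condition \eqref{eq:cut} holds because $m$ has opposite signs on
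the two families of discs.\ep

\section{Trace estimates for the current across a cut}\label{s:trace}

In this section and the next there is no randomness. We consider
\[
D=D_0+\Phi,\qquad D_0=-i\sigma\cdot\nabla,\qquad
|\Phi(x)|\le C_0\langle x\rangle^N,
\]
with $\Phi$ measurable and Hermitian. This operator is essentially self-adjoint
on $C_c^\infty$. Indeed, $D^*\psi=\pm i\psi$ implies $\psi\in H^1_{\rm loc}$ and
$\|\varphi\psi\|\le\||\nabla\varphi|\psi\|$ for real $\varphi\in C_c^\infty$,
whence $\psi=0$.

Fix a cut $\gamma$. Rigid motions change $\rho$ by a bounded factor, and they
preserve our class of operators, acting on spinors by a unitary that commutes
with $\sigma_3$. So we may assume that the dividing point is the origin, that
$\gamma\cap\cB(0,\delta)$ is the vertical diameter for some $\delta>0$, and that
$\gamma_+$ starts upwards. Let $\Omega$ be the component of
$\bR^2\setminus\gamma$ containing the right half of $\cB(0,\delta)$. With a
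fixed smooth probability density $\eta$ supported in $\cB(0,1)$, put
\[
\chi=\chi_\gamma=\one_\Omega*\eta,\qquad J=i[D,\chi]=\sigma\cdot\nabla\chi .
\]
The current $J$ is bounded and supported within distance one of $\gamma$.

Let $\Lambda>0$. We call $D$ \emph{$\Lambda$-gapped along $\gamma$} if, for some
$\kappa,r_0>0$,
\begin{equation}\label{eq:gap}
\|D\psi\|\ge\Lambda\|\psi\|\qquad\text{for }
\psi\in C_c^\infty\big(\cB(x,\kappa\rho(x))\big),\quad x\in\gamma,\quad|x|\ge r_0 .
\end{equation}
A family of pairs $(D,\gamma)$ is \emph{uniformly} gapped if the constants
$\Lambda,\kappa,r_0,C_0,N$ can be chosen in common. We write
$I=(-\Lambda/2,\Lambda/2)$ and $P=\one_I(D)$. Let
$\varphi_n=\varphi_0(\cdot-n)$, $n\in\bZ^2$, be a smooth partition of unity with
$\varphi_0$ supported in $\cB(0,1)$.

\begin{propo}\label{p:trace}
If $D$ is $\Lambda$-gapped along $\gamma$ and $\dist(n,\gamma)\le r$, then
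\[
\|\varphi_nP\|_1\le C\langle n\rangle^{3N}e^{-c\rho(n)} .
\]
Here $C,c>0$ depend only on $r,\Lambda,\kappa,r_0,C_0,N$.
\end{propo}

\noindent{\bf Proof.} Choose cutoffs
$\varphi^{(0)}=\varphi_n,\varphi^{(1)},\varphi^{(2)},\varphi^{(3)}$ supported in
$\cB(n,2)$, each equal to one on the support of its predecessor. They are
translates of fixed functions. For $\psi\in\Dom D$ and $l=0,1,2$,
\begin{equation}\label{eq:param}
\varphi^{(l)}\psi=X_l\varphi^{(l+1)}D\psi+Y_l\varphi^{(l+1)}\psi,
\end{equation}
where
\[
X_l=\varphi^{(l+1)}(D_0-i)^{-1}\varphi^{(l)},\qquad
Y_l=-\varphi^{(l+1)}(D_0-i)^{-1}
\big(i\sigma\cdot\nabla\varphi^{(l)}+(\Phi+i)\varphi^{(l)}\big).
\]
We use the inequality $\|f(x)g(-i\nabla)\|_3\le C\|f\|_{L^3}\|g\|_{L^3}$ for the
Schatten norm \cite[Theorem 4.1]{s}. It gives
$\|X_l\|_3+\|Y_l\|_3\le C\langle n\rangle^N$. Three applications of
\eqref{eq:param} yield, for $\psi\in\Ran P$,
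\begin{equation}\label{eq:local}
\varphi_n\psi=\sum_{j=0}^3T_{n,j}\one_{\cB(n,2)}D^j\psi,\qquad
\|T_{n,j}\|_1\le C\langle n\rangle^{3N}.
\end{equation}
The operators $T_{n,j}$ depend only on the restriction of $\Phi$ to $\cB(n,2)$.

It remains to estimate $\|\one_{\cB(n,2)}P\|$ for large $n$. Take $x\in\gamma$
with $|x-n|\le r$ and set $\alpha(t)=\|\one_{\cB(x,t)}P\|$. Suppose that
$t+4/\Lambda<\kappa\rho(x)$. Choose a Lipschitz function $0\le\varphi\le1$ with
$|\nabla\varphi|\le\Lambda/4$, equal to one on $\cB(x,t)$ and to zero outside
$\cB(x,t+4/\Lambda)$. By approximation, \eqref{eq:gap} applies to $\varphi P\xi$
for every $\xi$. Since $DP=P(DP)$ and $\|DP\|\le\Lambda/2$,
\begin{equation}\label{eq:iterate}
\Lambda\alpha(t)\le\|\varphi DP\|+\||\nabla\varphi|P\|
\le\tfrac34\Lambda\,\alpha(t+4/\Lambda).
\end{equation}
Iteration gives $\alpha(r+2)\le Ce^{-c\rho(n)}$. Insert this in
\eqref{eq:local}.\ep

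The bound is summable over $n$. So $FP$ is trace class for every bounded
function $F$ supported within a bounded distance of $\gamma$. In particular
\[
\mu(\Delta)=\Tr\big(J\one_\Delta(D)\big),\qquad\Delta\subset I,
\]
defines a finite signed measure, the \emph{current measure}.

\begin{propo}\label{p:current}
Let $D$ be $\Lambda$-gapped along $\gamma$.
\begin{enumerate}
\item If the restriction of $D$ to $\Ran\one_\Delta(D)$ has purely singular
spectrum, then $\mu(\Delta)=0$.
\item The measure $\mu$ does not change if we add to $\chi$ a smooth function
$\varphi$ that is supported within a bounded distance of $\gamma$, with
$\varphi$ and $\nabla\varphi$ bounded.
\item It does not change if we add to $\Phi$ a bounded Hermitian $W$ of compact
support.
\item Let $(D_q,\gamma_q)$ be uniformly $\Lambda$-gapped. Suppose that on each
bounded set $\Phi_q=\Phi$ and $\chi_{\gamma_q}=\chi_\gamma$ for large $q$. Then
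$\int g\,d\mu_q\to\int g\,d\mu$ for $g\in C_c^\infty(I)$.
\end{enumerate}
\end{propo}

\noindent{\bf Proof.} 1. Let $T$ and $X$ be the compressions of $D$ and $\chi$
to $\Ran\one_\Delta(D)$. They are bounded, and $\mu(\Delta)=i\Tr[T,X]$. As in
\cite{cp}, there are finite rank projections $F_q$ with $F_q\to1$ strongly and
$\|[F_q,T]\|_1\to0$. To see this, represent a cyclic subspace as $L^2(\nu)$ with
$\nu$ finite and singular. Choose finitely many disjoint intervals of total
length at most $q^{-2}$ that carry all but $q^{-2}$ of $\nu$. The projection
onto the span of their indicator functions commutes with $T$ up to $2q^{-2}$ in
trace norm. Let $F_q$ be the sum of these projections over the first $q$ cyclic
subspaces. Then
\[
\Tr[T,X]=\lim_q\Tr\big(F_q[T,X]\big)=\lim_q\Tr\big([F_q,T]X\big)=0 .
\]

2. The change of $\mu(\Delta)$ is the trace of the commutator of a bounded
operator with the trace class operator $\one_\Delta(D)\varphi\one_\Delta(D)$.
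It is therefore zero.

3. By linearity it suffices to test $\mu$ against real $g\in C_c^\infty(I)$ with
$\int g=1$. Put
\[
u(\lambda)=\exp\Big(2\pi i\int_{-\infty}^\lambda g\Big),\qquad
f=u-1\in C_c^\infty(I).
\]
Choose a real $h\in C_c^\infty(I)$ equal to one near the support of $f$. Then
\[
[u(D),\chi]=[f(D),\chi]\,h(D)+f(D)\,[h(D),\chi].
\]
Write $f$ and $h$ as Fourier integrals and use
$[e^{itD},\chi]=\int_0^te^{i(t-s)D}Je^{isD}ds$. Since $Jh(D)$ and $f(D)J$ are
trace class, so are both terms. By cyclicity, their traces against $\bar u(D)$
are $-i\int\bar uf'h\,d\mu$ and $-i\int\bar ufh'\,d\mu=0$. Hence
\begin{equation}\label{eq:unitary}
2\pi\int g\,d\mu=\Tr\big(\chi-u(D)^*\chi\,u(D)\big).
\end{equation}
The operator $D'=D+W$ is also $\Lambda$-gapped. Moreover,
\[
u(D')-u(D)=\big(f(D')-f(D)\big)h(D)+f(D')\big(h(D')-h(D)\big).
\]
This is trace class by Duhamel's formula, because $Wh(D)$ and $f(D')W$ are.
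Thus $u(D')=Zu(D)$ with $Z$ unitary and $Z-1$ trace class. Since
$\Tr(Z^*\chi Z-\chi)=0$, the right side of \eqref{eq:unitary} is the same for
$D$ and $D'$.

4. The operators $D_q$ converge to $D$ on the common core $C_c^\infty$, hence in
the strong resolvent sense. For fixed $n$ and large $q$, \eqref{eq:local} gives
\[
\Tr\big(J_q\varphi_ng(D_q)\big)
=\sum_{j=0}^3\Tr\big(JT_{n,j}\one_{\cB(n,2)}D_q^jg(D_q)\big),
\]
with trace class operators $T_{n,j}$ that do not depend on $q$. This converges
to $\Tr(J\varphi_ng(D))$. Sum over $n$, using Proposition~\ref{p:trace} for
dominated convergence.\ep

Parts 3 and 4 give a \emph{patching rule}. Suppose that the potentials equal to
$\Phi'$ on $\cB(0,q)$ and to $\Phi$ elsewhere, $0\le q\le\infty$, are uniformly
$\Lambda$-gapped along $\gamma$. Then $\Phi$ and $\Phi'$ have the same current
measure.

\section{The dilation procedure}\label{s:dilation}

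We call $\Phi$ \emph{$\Lambda$-massive along $\gamma$} if, for some
$\kappa,r_0>0$,
\[
\pm\tfrac12(\sigma_3\Phi+\Phi\sigma_3)\ge\Lambda\qquad
\text{on }\cB(x,\kappa\rho(x)),\quad x\in\gamma_\pm,\quad|x|\ge r_0 .
\]
Since $\re\langle\sigma_3\psi,D_0\psi\rangle=0$, this implies \eqref{eq:gap}.
The condition is pointwise. By the patching rule, all $\Lambda$-massive
potentials therefore have the same current measure on $I$.

\begin{propo}\label{p:value}
If $\Phi$ is $\Lambda$-massive along $\gamma$, then $d\mu=-d\lambda/2\pi$ on
$I$.
\end{propo}

\noindent{\bf Proof.} For $\beta\ge1$ define
\[
\epsilon_\beta(y)=\sgn\big(\dist(y,\beta\gamma_-)-\dist(y,\beta\gamma_+)\big)
=\epsilon_1(y/\beta).
\]
By \eqref{eq:cut} and compactness, $\dist(x,\gamma_\mp)\ge c\min(|x|,\rho(x))$
for all $x\in\gamma_\pm$, with a new $c>0$. Also
$\rho(x)\le4\beta\rho(x/\beta)$. Hence, for $x\in\beta\gamma_\pm$ with
$|x|\ge1$,
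\[
\dist(x,\beta\gamma_\mp)\ge c\min\big(|x|,\beta\rho(x/\beta)\big)\ge c'\rho(x),
\]
where $c'>0$ does not depend on $\beta$. So $\epsilon_\beta=\pm1$ on
$\cB(x,c'\rho(x)/2)$, and $\epsilon_\beta\sigma_3$ is $1$-massive along
$\beta\gamma$, uniformly in $\beta$.

Let $\mu^M$ be the current measure of $D^M=D_0+M\epsilon_1\sigma_3$ along
$\gamma$. For $|E|\le M/4$ both $M\epsilon_1\sigma_3$ and
$M\epsilon_1\sigma_3-E$ are $M/2$-massive. It follows that
\[
\int g(\lambda-E)\,d\mu^M(\lambda)=\int g\,d\mu^M\qquad
\text{for }g\in C_c^\infty(-M/4,M/4).
\]
Thus $d\mu^M=c_\gamma\,d\lambda$ on $(-M/4,M/4)$. The constant $c_\gamma$ does
not depend on $M$, since any two of these measures agree near zero. Taking
$M\ge2\Lambda$ shows that $d\mu=c_\gamma\,d\lambda$ on $I$.

Dilation by $\beta$ transforms $D^\beta$ into
$\beta(D_0+\epsilon_\beta\sigma_3)$, and it transforms $J$ into
$\beta\,\sigma\cdot\nabla(\chi_\gamma(\cdot/\beta))$. By
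Proposition~\ref{p:current}(2) we may then replace $\chi_\gamma(\cdot/\beta)$ by
$\chi_{\beta\gamma}$. So for $g\in C_c^\infty(-1/4,1/4)$,
\[
\Tr\big(\sigma\cdot\nabla\chi_{\beta\gamma}\;g(D_0+\epsilon_\beta\sigma_3)\big)
=\frac1\beta\int g(\lambda/\beta)\,d\mu^\beta(\lambda)=c_\gamma\int g .
\]
Now let $\beta\to\infty$. On any bounded set, eventually
$\epsilon_\beta=\sgn x_2$ and $\chi_{\beta\gamma}=\chi_\infty(x_1)$, where
$\chi_\infty$ increases from $0$ to $1$. Proposition~\ref{p:current}(4) gives
\[
c_\gamma\int g=\Tr\big(\sigma_1\chi_\infty'(x_1)\,g(\sigma_1p_1+h_0)\big),
\qquad p_1=-i\partial_1,\quad h_0=-i\sigma_2\partial_2+\sigma_3\sgn x_2 .
\]
This is the domain wall of \cite{jr}. The operator $h_0$ anticommutes with
$\sigma_1$, and $h_0^2=-\partial_2^2+1+2\sigma_1\delta(x_2)$ has spectrum
$\{0\}\cup[1,\infty)$. Its kernel is spanned by $e^{-|x_2|}(1,-1)$, on which
$\sigma_1=-1$. Hence in $(-1,1)$ the operator $\sigma_1p_1+h_0$ reduces to
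$-p_1$ on $L^2(\bR)$. The trace equals
\[
-\Tr\big(\chi_\infty'\,g(-p_1)\big)=-\frac1{2\pi}\int g ,
\]
so $c_\gamma=-1/2\pi$.\ep

\noindent{\bf Proof of Theorem~\ref{thm:main}(3).} Take the cut of
Proposition~\ref{p:corridors}. The matrix $\sigma\cdot A$ anticommutes with
$\sigma_3$, and in the corridors $|m|$ grows faster than every power of
$\log|x|$. So for every $E\in\bR$ the potential
$\Phi=-\sigma\cdot A+m\sigma_3+V-E$ is $1$-massive along $\gamma$. By
Proposition~\ref{p:value}, $\mu(\Delta)\neq0$ for every $\Delta\subset I$ of
positive measure. By Proposition~\ref{p:current}(1), the absolutely continuous
spectrum fills $(E-1/2,E+1/2)$.\ep

\section{Magnetic corridors}\label{s:magnetic}

Let $A$ and $B$ be as in Theorem~\ref{thm:main}(1), and let $\gamma$ be the cut
of Proposition~\ref{p:corridors}. With $Q$ the closure of $\Pi_1+i\Pi_2$,
\[
\sigma\cdot\Pi=\begin{pmatrix}0&Q^*\\Q&0\end{pmatrix},\qquad
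Q^*Q=\Pi^2-B,\qquad QQ^*=\Pi^2+B .
\]

\begin{propo}\label{p:magnetic}
Let $|E|>v\ge0$ and $\Lambda=(|E|-v)/2$. Name the halves of $\gamma$ so that
$\pm EB\to-\infty$ in the corridor of $\gamma_\pm$. Then the operators
$\sigma\cdot\Pi+V-E$ with $\|V\|_\infty\le v$ are uniformly $\Lambda$-gapped
along $\gamma$, and their current measure is $-d\lambda/2\pi$ on $I$.
\end{propo}

\noindent{\bf Proof.} Put $M_0=|E|+v+\Lambda$. Adding $M_0\epsilon_1\sigma_3$
makes the potential $\Lambda$-massive. By the patching rule and
Proposition~\ref{p:value}, it suffices to prove \eqref{eq:gap} uniformly for
\[
D=\sigma\cdot\Pi+V-E+W\sigma_3,\qquad W=M_0\epsilon_1\one_{\cB(0,q)},\qquad
0\le q\le\infty .
\]
Suppose that $E>0$. Let $\psi=(\psi_1,\psi_2)$ be supported in
$\cB(x,\kappa\rho(x))$ with $x\in\gamma_+$ and $\kappa$ small. Given $M$, we
have $B\le-M$ and $W\ge0$ on this disc once $|x|$ is large. Therefore
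\begin{gather*}
2M\|\psi_1\|^2\le\|Q\psi_1\|^2-\|Q^*\psi_1\|^2\le\|\sigma\cdot\Pi\psi\|^2,\\
\re\langle\sigma_3\psi,D\psi\rangle\ge(E-v)\|\psi\|^2-2E\|\psi_1\|^2 .
\end{gather*}
If $\|D\psi\|\le\Lambda\|\psi\|$, then
$\|\sigma\cdot\Pi\psi\|\le2M_0\|\psi\|$, and so
\[
\Lambda\|\psi\|^2\ge\big(2\Lambda-4EM_0^2/M\big)\|\psi\|^2 .
\]
For $M>4EM_0^2/\Lambda$ this forces $\psi=0$.

For $x\in\gamma_-$ we have $B\ge M$ and $W\le0$. The same argument applies with
$-\sigma_3$ in the scalar product and $\psi_2$ in place of $\psi_1$. For $E<0$
the two components exchange their roles.\ep

Together with Proposition~\ref{p:current}(1), this proves
Theorem~\ref{thm:main}(2).

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:main}(1).} We have $H=Q^*Q+V$. Fix
$E>v:=\|V\|_\infty$ and put $k=\sqrt E$. Apply Proposition~\ref{p:magnetic} with
$k$ and $v/k$ in place of $E$ and $v$. It shows that
\[
\cD=\sigma\cdot\Pi+\diag(V/k,0)-k
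\]
is $\Lambda$-gapped along $\gamma$ with $\Lambda=(k-v/k)/2$, uniformly over all
potentials bounded by $v$. Define
\[
I'=\{\lambda:|\lambda-E|<k\Lambda/2\}\subset(0,\infty),\qquad P'=\one_{I'}(H),
\qquad\Gamma\psi=(\psi,Q\psi/k).
\]
The operator $\Gamma P'$ is bounded. For $\psi\in\Ran P'$,
\begin{equation}\label{eq:lift}
\cD\,\Gamma\psi=k^{-1}\diag(1,0)\,\Gamma(H-E)\psi .
\end{equation}

\emph{Trace estimates.} By \eqref{eq:lift}, inequality \eqref{eq:iterate} holds
for $\alpha(t)=\|\one_{\cB(x,t)}\Gamma P'\|$. Inserting \eqref{eq:lift} in
\eqref{eq:param} gives
\[
\varphi_n\Gamma\psi=\sum_{j=0}^3T'_{n,j}\one_{\cB(n,2)}\Gamma(H-E)^j\psi .
\]
The operators $T'_{n,j}$ are local and bounded in trace norm as in
\eqref{eq:local}. Thus $\varphi_n\Gamma P'$ satisfies the estimate of
Proposition~\ref{p:trace}, uniformly in $V$.

Put $\omega=(\partial_1+i\partial_2)\chi$, so that $[Q,\chi]=-i\omega$. In the
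sense of forms,
\[
i[H,\chi]=Q^*\omega+\bar\omega Q=k\,\Gamma^*J\Gamma .
\]
So $\nu_V(\Delta)=k\Tr\big((\Gamma P')^*J\Gamma P'\one_\Delta(H)\big)$ is a
finite signed measure on $I'$. The proof of Proposition~\ref{p:current}(1)
applies to $H$ and $\nu_V$ unchanged. It remains to show that
$d\nu_V=-d\lambda/2\pi$.

\emph{Removal of $V$.} Let $K=(H+v+1)^{-1}$. Then $\Gamma K$ is bounded and
$i[K,\chi]=-k(\Gamma K)^*J\Gamma K$, so $[K,\chi]P'$ is trace class. Functions
of $H$ of class $C_c^\infty(I')$ are smooth compactly supported functions of
$K$. We can therefore derive \eqref{eq:unitary} with $e^{itK}$ in place of
$e^{itD}$. The factor $-K^2$ in the commutator cancels against the chain rule,
and we obtain
\[
2\pi\int g\,d\nu_V=\Tr\big(\chi-u(H)^*\chi\,u(H)\big).
\]
Let $V_q=V\one_{\bR^2\setminus\cB(0,q)}$, with corresponding $H_q$, $K_q$,
$P'_q$. Since $V-V_q$ has compact support, $K_q-K=K_q(V-V_q)K$ becomes trace
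class on multiplication by $P'$ from the right or by $P'_q$ from the left. As in
Proposition~\ref{p:current}(3), $u(H_q)-u(H)$ is trace class and
$\nu_{V_q}=\nu_V$.

As $q\to\infty$, $H_q$ tends to $H_\infty=Q^*Q$ in the strong resolvent sense.
For $f\in C_c^\infty(I')$ we have
\[
\Gamma f(H_q)=\Gamma(H_\infty+1)^{-1}(H_q-V_q+1)f(H_q),
\]
so these operators and their adjoints converge strongly. The argument of
Proposition~\ref{p:current}(4), with the operators $T'_{n,j}$, now gives
$\nu_V=\nu_0$.

\emph{The case $V=0$.} Let $g\in C_c^\infty(I')$ be real, and write
$D_A=\sigma\cdot\Pi$. Multiplying out the matrices shows that
\[
\int g\,d\nu_0=2\re\Tr\big(\bar\omega\,Qg(Q^*Q)\big)
=\Tr\big(JD_A\,g(D_A^2)\big).
\]
Conjugation by $\sigma_3$ reverses both $J$ and $D_A$. So the positive and the
negative spectrum of $D_A$ contribute equally to the last trace. If $\lambda>0$
and $\lambda^2\in I'$, then $\lambda-k\in I$. By Proposition~\ref{p:magnetic},
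\[
\int g\,d\nu_0=-\frac2{2\pi}\int_0^\infty\lambda\,g(\lambda^2)\,d\lambda
=-\frac1{2\pi}\int g .
\]
Hence the absolutely continuous spectrum of $H$ fills $I'$. Since $E>v$ was
arbitrary, the proof is complete.\ep

\section{The network}\label{s:network}

The first step below is the mechanism of \cite[Theorem 4.7]{abj1}, applied to
our corridors. The second is a unitary version of an argument of \cite{jl}.

\medskip
\noindent{\bf Proof of Theorem~\ref{thm:network}.} Far out in the corridor of
$\gamma_+$, choose a path to infinity through the centres of white faces,
passing from one face to the next through a common vertex. Choose such a path
through black faces in the corridor of $\gamma_-$, at distance more than two
from the first. Let $X_+$ and $X_-$ be the sets of vertices used.

Prolong the white path from its starting point until it first reaches a face
with a corner in $X_-$. This adds finitely many vertices to $X_+$, none of them
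in $X_-$. The face reached shares a link $e$ with a face of the black path. Join
the two paths across $e$, and drop the initial part of the black one. The
resulting curve tends to infinity in both directions. It meets the lattice only
in $X_+$, in $X_-$ and at the midpoint of $e$.

Define $U'$ by setting $(t_v,r_v)=(1,0)$ on $X_+$ and $(t_v,r_v)=(0,1)$ on
$X_-$. By Proposition~\ref{p:corridors},
$\sum_{X_+}r_v+\sum_{X_-}t_v<\infty$, so $U-U'$ is trace class.

A trajectory of $U'$ can cross the curve only on $e$, and always in the same
direction. A closed trajectory has intersection number zero with the curve, so
it cannot use $e$. Thus $\langle\delta_e,U'^n\delta_e\rangle=0$ for $n\ne0$, and
the spectral measure of $\delta_e$ for $U'$ is Lebesgue measure. Unitaries that
differ by a trace class operator have unitarily equivalent absolutely continuous
parts \cite{bk}. This proves the first assertion.

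Now let the phases be independent and uniform. For a finite set $X$ of links,
with coordinate projection $p_X$, and for $|z|<1$, put
\[
M_X(z)=z\,p_XS\big(1-zD_\omega(1-p_X)S\big)^{-1}p_X .
\]
Decomposition according to the returns to $X$ gives
$p_X(1-zU)^{-1}p_X=(1-M_XD_\omega)^{-1}$ on $\Ran p_X$. Since
$\re(1-zU)^{-1}\ge1/2$, the analytic function $M_X$ takes contractive values. It
does not depend on the phases in $X$.

Write $G_e=M_{\{e\}}$, and use the same symbols for radial boundary values. The
absolutely continuous part of the spectral measure of $\delta_e$ has the density
\begin{equation}\label{eq:density}
\frac{1-|G_e(z)|^2}{|1-\omega_eG_e(z)|^2}\qquad\text{at the point }\bar z .
\end{equation}

Let $f$ be a successor of $e$, and put $M=M_{\{e,f\}}$. Then
$M_{fe}(z)=zS_{fe}+O(z^2)$ does not vanish identically. So its boundary value is
nonzero for almost every $z$ on the circle. Fix such a $z$. As $M$ is a
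contraction, $|M_{ee}|<1$ and $|M_{ff}|<1$. Moreover,
\[
M\binom{1}{\omega_f\xi}=\binom{G_e}{\xi},\qquad
\xi=\frac{M_{fe}}{1-\omega_fM_{ff}} .
\]
Hence $|G_e|=1$ exactly when $(1,\omega_f\xi)$ lies in the kernel of $1-M^*M$.
The map $\omega_f\mapsto\omega_f\xi$ is injective. So either $|G_e|<1$ for all
but at most one value of $\omega_f$, or $M$ is unitary. In the second case the
same identity, with $e$ and $f$ exchanged, gives $|G_f|=1$.

Thus, for almost every $(z,\omega)$, $|G_f|<1$ implies $|G_e|<1$. Any link can
be reached from any other along an oriented path. By the first assertion, for
almost every $(z,\omega)$ some link has $|G_f|<1$. Therefore all links do.

When $|G_e|<1$, the average of \eqref{eq:density} over $\omega_e$ equals one. So
the absolutely continuous part of the spectral measure of $\delta_e$ has mean
mass one. Almost surely, then, this measure has no singular part, for every
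$e$.\ep

\end{document}
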